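\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{theo}{\bf Theorem}[subsection]
\newtheorem{propo}[theo]{\bf Proposition}
\newtheorem{lemma}[theo]{\bf Lemma}
\newtheorem{definition}[theo]{\bf Definition}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bN{\mathbb{N}}
\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bD{\mathbb{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\bs{\mathbf{s}}
\def\bt{\mathbf{t}}
\def\br{\mathbf{r}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\title[Real Schubert varieties and Hecke algebras]{Real Schubert varieties and Hecke algebras with unequal parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

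\begin{document}

\begin{abstract}
Let $X$ be the flag manifold of a real semisimple Lie group, or the affine flag variety of its loop group. Each Schubert variety in $X$ carries a complex of $\bF_2$-sheaves, defined by Hone, which plays the role of intersection cohomology. We determine these complexes for all real forms (Hone had treated finite dimensional split groups). We show that their equivariant versions form a monoidal category whose Grothendieck ring is the Hecke algebra with unequal parameters given by the root multiplicities. The category without equivariance depends only on finitely many Stiefel--Whitney numbers, which we compute for every real flag manifold. For most non-split groups one obtains a geometric model of the Hecke category with the exotic grading of Antor and Elias. The groups $SO(n,n+k)$ with $2\le k<n$ give different categories and different positive bases. Parity vanishing and the decomposition theorem are not available here; they are replaced by a surjectivity property of stalks which comes from Bott--Samelson cycles.
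\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix an involution $\sigma$ of a compact simply connected Lie group $G$. Write $K=G^\sigma$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$, let $M$ be the centralizer in $K$ of a maximal abelian subspace of $\mathfrak p$, and let $\mathfrak g_0=\mathfrak k\oplus i\mathfrak p$ be the corresponding real form. Throughout the paper $X=\cK/M$ is one of the following two spaces:
\begin{itemize}
\item the {\it real flag manifold} of $\mathfrak g_0$, for which $\cK=K$;
\item the {\it real affine flag variety} of $\mathfrak g_0$, for which $\cK$ is the group of algebraic loops $\gamma:S^1\to G$ with $\gamma(\bar z)=\sigma(\gamma(z))$.
\end{itemize}
Let $(W,S)$ be the Weyl group of the symmetric space $G/K$ in the first case, and its affine Weyl group in the second. The space $X$ is a union of Bruhat cells $C_w$, $w\in W$. For $s\in S$ the number $m_s=\dim C_s$ is the multiplicity of the simple root of $s$ plus that of its double. If $w=s_1\cdots s_l$ is reduced, then $C_w$ has dimension $L(w)=m_{s_1}+\dots+m_{s_l}$.

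These data define a Hecke algebra $\mathbf H$ over $\bZ[q^{\pm1}]$. It has a basis $T_w$, $w\in W$, with
$$T_wT_s=T_{ws}\ \ \text{if } ws>w,\qquad T_s^2=(q^{m_s}-1)T_s+q^{m_s},$$
and a bar involution given by $\bar q=q^{-1}$ and $\overline{T_s}=T_s^{-1}$. The parameters $q^{m_s}$ are in general unequal.

For equal parameters, the Hecke algebra is the split Grothendieck ring of a category of complexes on a complex flag variety: one can use intersection complexes \cite{Sp} or parity sheaves \cite{JMW}. The problem we consider is to find such a description for unequal parameters. It cannot produce the Kazhdan--Lusztig basis, which then has negative coefficients. The known geometric constructions use traces of a diagram automorphism in place of dimensions (\cite[Chapter 16]{Lu}, see also \cite{El}), or else the $K$-theory of coherent sheaves \cite{Ka,An}. Antor and Elias \cite{AE} recently obtained a categorification of algebraic nature, by finding an exotic grading on the diagrammatic Hecke category of \cite{EW} in special characteristic.

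We solve this problem for the algebras $\mathbf H$ above, together with a problem about real varieties. Answering a question of Goresky and MacPherson \cite{GM}, Hone \cite{Ho} attached to a real variety a self-dual complex of $\bF_2$-sheaves on its real points, the {\it real geometric extension} (see Theorem \ref{hone} below). Let $\cE_w$ be this complex for the Zariski closure of $C_w$. Hone determined $\cE_w$ for the flag manifolds of split real forms, by comparing with complex Schubert varieties. We determine it for every $X$.

Let $\cH$ be the category of finite direct sums of shifts of the $\cE_w$. If $F$ is a complex whose cohomology sheaves are constant on each cell, we denote by $F_w$ the cohomology of its stalk at a point of $C_w$, and put
$$\ch F=\sum_{w\in W}\sum_i(\dim F_w^i)\,q^i\,T_w .$$

\begin{theorem}\label{first}
(a) The map $\ch$ is defined on $\cH$ and identifies the split Grothendieck group of $\cH$ with $\mathbf H$. It takes Verdier duality to the bar involution.

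(b) There is a full additive subcategory $\cH_M$ of the $M$-equivariant derived category of $X$, closed under convolution, such that forgetting the action gives a bijection between the isomorphism classes in $\cH_M$ and those in $\cH$. The map $\ch$ is a ring isomorphism from the split Grothendieck ring of $\cH_M$ onto $\mathbf H$.
\end{theorem}

\begin{corollary}\label{basis}
Write $\ch\cE_w=\sum_{x\le w}p_{x,w}T_x$ and $b_w=q^{-L(w)/2}\ch\cE_w$. Then $p_{x,w}\in 1+q\bN[q]$ for $x\le w$, and $p_{w,w}=1$. The $b_w$ form a bar invariant basis of $\mathbf H[q^{\pm1/2}]$ with structure constants in $\bN[q^{\pm1/2}]$. If the Zariski closure of $C_w$ has a small resolution defined over $\bR$, then $b_w$ is the Kazhdan--Lusztig basis element of \cite{Lu}.
\end{corollary}

Our second result makes $\cH$ computable. For $t\in S$ there is a sphere bundle $\pi_t:X\to X^t$ with fibre $S^{m_t}$. Let $D_t\in H^{m_t}(X)$ be the top Stiefel--Whitney class of its vertical tangent bundle. The closure $X_u$ of $C_u$ has a fundamental class mod 2, and we define the {\it Cartan numbers} of $X$ by
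$$c_{u,t}=\langle D_t,[X_u]\rangle\in\bF_2\qquad(u\in W,\ t\in S).$$
They vanish unless $L(u)=m_t$. The element $u$ need not be a reflection.

Given a word $\bs=(s_1,\dots,s_l)$ in $S$, take variables $y_j$ of degree $m_{s_j}$. For $J\subset\{1,\dots,l\}$ let $\bs_J$ be the corresponding subword and $y_J=\prod_{j\in J}y_j$. Define
\begin{align}
\xi_u(\bs)&=\sum_{J:\ \bs_J\text{ is a reduced word for }u}y_J,\label{xi}\\
A(\bs)&=\bF_2[y_1,\dots,y_l]\Big/\Big(y_j^2+y_j\sum_u c_{u,s_j}\,\xi_u(s_1,\dots,s_{j-1})\Big)_{1\le j\le l}.\label{alg}
\end{align}
Let $\xi_u\in H^*(X)$ be the basis dual to the $[X_u]$. We will see that $\xi_u\mapsto\xi_u(\bs)$ makes $A(\bs)$ into an $H^*(X)$-module.

\begin{theorem}\label{second}
(a) Hypercohomology is a fully faithful functor from $\cH$ to graded $H^*(X)$-modules.

(b) If $\bs$ is a reduced word for $w$, then $N=H^*(X;\cE_w)$ is the unique indecomposable summand of $A(\bs)$ on which $\xi_w$ acts nontrivially.

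(c) The Poincar\'e polynomial of $\sum_{u\ge x}\xi_uN\big/\sum_{u>x}\xi_uN$ is $q^{L(x)}p_{x,w}$.
\end{theorem}

\begin{corollary}\label{rescale}
Suppose that $X$ and $X'$ have the same $(W,S)$ and the same Cartan numbers. Then $p'_{x,w}(1)=p_{x,w}(1)$. If moreover $m'_s=r\,m_s$ for all $s$, then $p'_{x,w}(q)=p_{x,w}(q^r)$. In particular, for the flag manifold and for the affine flag variety of a split real form, the stalks of $\cE_w$ are those of the complex $\bF_2$-parity sheaf with degrees divided by two.
\end{corollary}

Call $X$ {\it decoupled} if $st$ has order $2$, $3$ or $4$ for all $s\ne t$ in $S$, and if $c_{u,t}=1$ exactly when $u\in S$ and $ut$ has order 3. The matrix $(c_{s,t})$ then defines a realization of $W$ over $\bF_2$ in which both Cartan entries on each edge of order 4 vanish. Its polynomial ring $R$ can be graded with $\deg\alpha_s=m_s$, which is the exotic grading of \cite{AE}. Let $\cS$ be the category of Soergel bimodules for this realization in the sense of Abe (Section \ref{bimod}); by \cite{Ab1,Ab2} it is a model for the diagrammatic Hecke category.

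\begin{theorem}\label{third}
(a) Let $\mathfrak g_0$ be simple, and neither split nor complex. Its flag manifold is decoupled unless $\mathfrak g_0$ is $\mathfrak e_{6(2)}$ or $\mathfrak{so}(n,n+k)$ with $2\le k<n$. There are decoupled affine flag varieties of each of the types $\tilde B_n$ $(n\ge3)$, $\tilde C_n$ $(n\ge2)$ and $\tilde F_4$.

(b) If $X$ is decoupled, then $\cH$ is equivalent, as a graded category, to the category obtained from $\cS$ by applying $\bF_2\otimes_R-$ to its graded morphism spaces.
\end{theorem}

\noindent{\bf Remarks.}
1. For $\mathfrak{so}(n,n+k)$ the values $k=1,\dots,n$ give $n$ bases which are different even at $q=1$. In Section \ref{examples} we exhibit an element for which $b_w$ is the Kazhdan--Lusztig element for every $k$, while the decoupled category gives a larger answer whenever $k<n$.

2. The last assertion of Corollary \ref{rescale} is Hone's theorem when $X$ is finite dimensional. For ordinary cohomology, the halving of degrees was found by Bott and Samelson \cite{BS}, and was upgraded to ring isomorphisms in \cite{HHP} and, for loop spaces, in \cite{JM}. Cohomology rings for uniform multiplicity are studied in \cite{HPT}. For complex flag manifolds, formulas (\ref{xi}) and (\ref{alg}) are due to Bott and Samelson \cite{BS} and Duan \cite{Du}.

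3. The outline of our proofs follows Springer \cite{Sp}, Soergel \cite{So1,So2}, and Juteau, Mautner and Williamson \cite{JMW}. The use of the classes $\xi_u$ to control stalks goes back to Ginzburg \cite{Gi}. Those arguments rest on purity or parity. Here the cells and the stalks occur in degrees of both parities, and the substitute is Proposition \ref{key}.

4. Our method reaches only parameters which occur as root multiplicities. In particular it does not cover $G_2$ with unequal parameters. No monoidal statement is claimed in Theorem \ref{third} (b).

\noindent{\bf Note.} All sheaves and (co)homology groups have coefficients in $\bF=\bF_2$, and all functors on sheaves are derived. Complexes on $X$ are semialgebraically constructible and have compact support. We write $H(F)$ for the total hypercohomology of $F$, and $\Hom^\bullet(F,F')=\bigoplus_i\Hom(F,F'[i])$.

\section{The complexes $\cE_w$ and the Hecke algebra}

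\subsection{Cohomology of the Bott--Samelson manifolds}

We use the following classical facts. See \cite{DKV,BT} for flag manifolds, and \cite[Sections 2 and 5]{Mi} and \cite{Na} for loop groups.
\begin{itemize}
\item The $C_w$ are $M$-invariant and form a CW decomposition of $X$, with $X_w=\bigcup_{u\le w}C_u$. The cell $C_e$ is the base point $o$. The Zariski closure of $C_w$ is a projective variety over $\bR$ of dimension $L(w)$.
\item For $s\in S$ there is a compact subgroup $K_s\supset M$ of $\cK$ with $K_s/M=X_s\cong S^{m_s}$. The projection $\pi_s:X\to X^s=\cK/K_s$ is a locally trivial bundle. If $ws>w$, then $\pi_s$ maps $C_w$ homeomorphically onto its image, and the preimage of this image is $C_w\sqcup C_{ws}$.
\end{itemize}
For a word $\bs=(s_1,\dots,s_l)$ let
$$Z(\bs)=\{(x_0,\dots,x_l)\in X^{l+1}\ :\ x_0=o,\ \pi_{s_j}(x_{j-1})=\pi_{s_j}(x_j)\text{ for all }j\},$$
and let $f:Z(\bs)\to X$ be the map $x_l$. Thus $Z(\bs)=K_{s_1}\times_M\dots\times_MK_{s_l}/M$ is an iterated sphere bundle of dimension $L(\bs)=\sum m_{s_j}$. The image of $f$ is the union of the cells $C_v$, where $v$ is the product of a subword. If $\bs$ is not reduced, all these cells have dimension less than $L(\bs)$. If $\bs$ is a reduced word for $w$, then $f$ has image $X_w$ and is a homeomorphism over $C_w$. In this case it is the map on real points of the Bott--Samelson resolution of the Zariski closure of $C_w$.

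For a reduced word for $w$, the class $[X_w]=f_*[Z(\bs)]$ is the nonzero element of $H_{L(w)}(X_w)$. So every cell is a cellular cycle, and the homology of a closed union of cells has a basis consisting of the classes $[X_w]$ it contains.

\begin{propo}\label{bs}
There is a ring isomorphism $H^*(Z(\bs))\cong A(\bs)$ under which $f^*\xi_u=\xi_u(\bs)$. The $y_J$ form a basis, $y_1\cdots y_l$ is the top class, and each $y_j$ lifts to $M$-equivariant cohomology.
\end{propo}

\begin{proof}
The bundle $Z(s_1,\dots,s_j)\to Z(s_1,\dots,s_{j-1})$ has the section $x_j=x_{j-1}$. The top Stiefel--Whitney class of its normal bundle is the pullback $d_j$ of $D_{s_j}$ by the map $x_{j-1}$. Let $a_j$ be the class dual to the section, and put $y_j=a_j+d_j$. Both summands have equivariant lifts. The class $y_j$ is the unique one of degree $m_{s_j}$ which vanishes on the section and is nonzero on the fibres. Its vanishing on the section gives $a_jy_j=0$, that is, $y_j^2=d_jy_j$. We pull $y_j$ back to $Z(\bs)$. By the Leray--Hirsch theorem the $y_J$ form a basis and these relations present the ring.

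Let $Z_J\cong Z(\bs_J)$ be the submanifold where $x_j=x_{j-1}$ for $j\notin J$. By the characterization above, $y_j$ restricts to zero on $Z_J$ if $j\notin J$, and to the corresponding class of $Z(\bs_J)$ if $j\in J$. Hence the basis $y_J$ is dual to the classes $[Z_J]$. Now $f_*[Z_J]=[X_u]$ if $\bs_J$ is a reduced word for $u$, and $f_*[Z_J]=0$ for dimension reasons if $\bs_J$ is not reduced. This gives $f^*\xi_u=\xi_u(\bs)$. Since $D_t=\sum_uc_{u,t}\xi_u$, it also gives the formula for $d_j$ used in (\ref{alg}).
\end{proof}

\subsection{Stalks of the Bott--Samelson complexes}

Put $B(\bs)=f_*\bF_{Z(\bs)}$ and $\theta_s=\pi_s^*\pi_{s*}$, and let $\delta$ be the skyscraper sheaf at $o$. Proper base change and Poincar\'e duality give
\begin{equation}\label{dual}
B(\bs)=\theta_{s_l}\cdots\theta_{s_1}\delta,\qquad \bD B(\bs)\cong B(\bs)[L(\bs)].
\end{equation}
With coefficients mod 2 we have $\pi_s^!=\pi_s^*[m_s]$, and therefore
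\begin{equation}\label{adj}
\Hom^\bullet(\theta_sF,F')\cong\Hom^\bullet(\pi_{s*}F,\pi_{s*}F')\cong\Hom^\bullet(F,\theta_sF'[m_s]).
\end{equation}

\begin{definition}
A complex $F$ on $X$ is taut if for every $w\in W$ its cohomology sheaves are constant on $C_w$ and the restriction $H(F)\to H^*(C_w;F)=F_w$ is surjective.
\end{definition}

Since $C_w$ is a cell, the first condition says that $F|_{C_w}$ is a sum of shifted constant sheaves. Sums, shifts and summands of taut complexes are taut.

\begin{propo}\label{key}
If $F$ is taut, then $\theta_sF$ is taut and $\ch(\theta_sF)=(\ch F)(1+T_s)$. In particular $B(\bs)$ is taut and
\begin{equation}\label{chb}
\ch B(\bs)=(1+T_{s_1})\cdots(1+T_{s_l}).
\end{equation}
\end{propo}

\begin{proof}
Write $\pi=\pi_s$ and $m=m_s$. Take $w<ws$, and put $C'=\pi(C_w)$ and $Y=C_w\sqcup C_{ws}$. Then $Y\to C'$ is a sphere bundle, $C_w$ is the image of a section, and $C_{ws}\to C'$ is a bundle with fibre $\bR^m$. In the triangle
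$$\pi_!(F|_{C_{ws}})\to(\pi_*F)|_{C'}\to\pi_*(F|_{C_w})\to$$
the outer terms are constant, with stalks $F_{ws}[-m]$ and $F_w$. So the middle term is constant on the cell $C'$, with stalk $H^*(Y;F)$. Consequently $\theta_sF$ is constant on both $C_w$ and $C_{ws}$, with this same stalk.

The map $H^*(Y;F)\to F_w$ is surjective, because already $H(F)\to F_w$ is. Hence the sequence
\begin{equation}\label{ses}
0\to H^*(Y,C_w;F)\to H^*(Y;F)\to F_w\to0
\end{equation}
is exact, and its first term is $F_{ws}[-m]$. The character formula follows, since
$$T_w(1+T_s)=T_w+T_{ws},\qquad T_{ws}(1+T_s)=q^m(T_w+T_{ws}).$$

The class $\xi_s$ is nonzero on the fibre $X_s$, hence on all fibres of $\pi$, as $X$ is path connected. It vanishes on the cell $C_w$. So $\xi_s|_Y$ is the image of the generator of $H^m(Y,C_w)$. Because $F$ is constant on $C_{ws}$, the product with this generator is an isomorphism
$$F_{ws}=H^*(C_{ws};F)\to H^{*+m}(Y,C_w;F).$$
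As $H(F)\to F_{ws}$ is surjective, $\xi_sH(F)$ restricts onto the first term of (\ref{ses}). We also know that $H(F)$ maps onto the last term. Therefore $H(F)\to H^*(Y;F)$ is surjective. For $x=w$ and for $x=ws$, this map is the composition
$$H(F)=H(\pi_*F)\to H(\theta_sF)\to(\theta_sF)_x,$$
so $\theta_sF$ is taut. The last assertion follows by induction, starting from $\delta$.
\end{proof}

Let $\cB$ be the category of summands of finite sums of shifts of the $B(\bs)$. Its objects are taut, and it is stable under $\bD$ by (\ref{dual}).

\begin{lemma}\label{extend}
Let $F,F'\in\cB$ be supported on a closed finite union of cells $Y$, and let $C_w$ be open in $Y$. Then $\Hom^\bullet(F,F')$ is finite dimensional and surjects onto $\Hom^\bullet(F|_{C_w},F'|_{C_w})$.
\end{lemma}

\begin{proof}
Let $i_u$ be the inclusion of $C_u$. The complex $i_u^!F'=\bD i_u^*\bD F'$ is constant, so
$$\dim\Hom^\bullet(i_u^*F,i_u^!F')=\dim F_u\cdot\dim(\bD F')_u.$$
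If $i$ is the inclusion of $Y\setminus C_w$, there is an exact sequence
$$\Hom^\bullet(i^*F,i^!F')\to\Hom^\bullet(F,F')\to\Hom^\bullet(F|_{C_w},F'|_{C_w}).$$
Removing the remaining cells one at a time, we find
\begin{equation}\label{ineq}
\dim\Hom^\bullet(F,F')\le\sum_u\dim F_u\cdot\dim(\bD F')_u,
\end{equation}
and equality implies the surjectivity we want. Both sides of (\ref{ineq}) are additive in $F$ and in $F'$. So it suffices to prove equality for $F=B(\bs)$ and $F'=B(\bt)$.

Write $\prod_j(1+s_j)=\sum_un_u(\bs)u$ in $\bZ[W]$. By (\ref{chb}) at $q=1$ we have $\dim B(\bs)_u=n_u(\bs)$. Let $\br$ be the word $\bs$ followed by the reverse of $\bt$. By (\ref{adj}),
$$\dim\Hom^\bullet(B(\bs),B(\bt))=\dim\Hom^\bullet(B(\br),\delta)=n_e(\br)=\sum_un_u(\bs)n_u(\bt).$$
In view of (\ref{dual}), this is the required equality.
\end{proof}

In particular $\cB$ is a Krull--Schmidt category. To relate it to $\cH$ we recall Hone's construction.

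\begin{theo}\label{hone}{\rm(\cite{Ho})}
Let $Y$ be an irreducible real variety of dimension $d$ with a smooth real point, and let $g:\tilde Y\to Y$ be a resolution. Decompose $g_*\bF_{\tilde Y(\bR)}$ into indecomposable summands. The sum of those with $d$-dimensional support is independent of $g$ up to isomorphism. It is called the real geometric extension of $Y$.
\end{theo}

\begin{propo}\label{class}
If $\bs$ is a reduced word for $w$, then $\cE_w$ is the unique indecomposable summand of $B(\bs)$ which is nonzero on $C_w$. Every indecomposable object of $\cB$ is a shift of some $\cE_w$. Thus $\cB=\cH$.
\end{propo}

\begin{proof}
We have $B(\bs)|_{C_w}=\bF$, so exactly one summand in a decomposition of $B(\bs)$ is nonzero on $C_w$. The others are supported in smaller dimension. This proves the first claim.

Let $F\in\cB$ be indecomposable, and let $C_w$ be open in its support. Some $\bF[j]$ is a summand of $F|_{C_w}$. By Lemma \ref{extend}, the inclusion and the projection extend to morphisms $\cE_w[j]\to F\to\cE_w[j]$. Their composition is the identity on $C_w$, so it is not nilpotent. As $\End(\cE_w)$ is a finite dimensional local algebra, the composition is invertible. Hence $F\cong\cE_w[j]$.
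\end{proof}

\subsection{Convolution}

We now pass to the $M$-equivariant derived category \cite{BL}. The convolution $F*F'$ is defined as usual: the pullback of $F\boxtimes F'$ to $\cK\times X$ descends to $\cK\times_MX$, and is pushed forward by the action map. The $B(\bs)$ are naturally equivariant, and the description of $Z(\bs)$ as a twisted product gives
\begin{equation}\label{conv}
B(\bs)*B(\bt)\cong B(\bs\bt),
\end{equation}
where $\bs\bt$ is the concatenated word. We define $\cH_M$ as the category of summands of finite sums of shifts of the equivariant complexes $B(\bs)$. By (\ref{conv}) it is closed under convolution.

\begin{lemma}\label{equiv}
The forgetful functor $\cH_M\to\cH$ is bijective on isomorphism classes.
\end{lemma}

\begin{proof}
Put $R_M=H^*(BM)$. We claim that $\Hom^\bullet_M(B(\bs),B(\bt))$ is a free $R_M$-module of finite rank, and that the forgetful functor identifies its reduction modulo $R_M^{>0}$ with $\Hom^\bullet(B(\bs),B(\bt))$.

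The adjunctions (\ref{adj}) hold equivariantly, are $R_M$-linear, and commute with the forgetful functor. So we may assume $B(\bt)=\delta$. The map $H_M^*(Z(\bs))\to H^*(Z(\bs))$ is surjective by Proposition \ref{bs}, and $H^*(Z(\bs))\to B(\bs)_e$ is surjective by Proposition \ref{key}. Lifting a homogeneous basis of $B(\bs)_e$, we get an equivariant morphism from a sum of shifted constant sheaves on the point $o$ to $B(\bs)|_o$. It is an isomorphism, since it is one after forgetting the action. The claim follows, because $\Hom^\bullet_M(B(\bs),\delta)=\Hom^\bullet_M(B(\bs)|_o,\bF)$.

The claim passes to summands. Thus the forgetful functor is full, and its kernel on $\End_M(F)$ is the degree zero part of $R_M^{>0}\End^\bullet_M(F)$. This ideal is nilpotent, because $\End^\bullet_M(F)$ is bounded below. So idempotents and isomorphisms lift.
\end{proof}

\noindent{\it Proof of Theorem \ref{first}.}
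By Propositions \ref{key} and \ref{class}, $\ch$ is defined on $\cH$, and the split Grothendieck group is free over $\bZ[q^{\pm1}]$ on the classes of the $\cE_w$. Here $q$ acts as the shift $[-1]$. The element $\ch\cE_w$ is $T_w$ plus a combination of the $T_x$ with $x<w$, so $\ch$ is bijective.

By the same triangularity, the classes of the $B(\bs)$ span the group. Compatibility with duality and with products can therefore be checked on these classes. The first follows from (\ref{dual}), (\ref{chb}) and $\overline{1+T_s}=q^{-m_s}(1+T_s)$. The second follows from (\ref{chb}), (\ref{conv}) and Lemma \ref{equiv}.
\hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{basis}.}
Let $\bs$ be a reduced word for $w$. The stalks of $B(\bs)$ lie in nonnegative degrees. The space $H^0(Z(\bs))$ is spanned by $1$. This class is nonzero in the stalk at $w$, so it belongs to the summand $\cE_w$, and it is nonzero in the stalk at every point of $X_w$. By tautness we get $p_{x,w}(0)=1$ for $x\le w$.

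From (\ref{dual}) we obtain $\bD\cE_w\cong\cE_w[L(w)]$, so $b_w$ is bar invariant. The structure constants are, up to powers of $q^{1/2}$, graded multiplicities in convolution products.

Finally, suppose that there is a small resolution $g$, and let $x<w$. Over a general point of $C_x$ the fibre of $g$ has dimension less than $(L(w)-L(x))/2$. By Theorem \ref{hone} the stalk of $\cE_w$ is a summand of the cohomology of the real points of this fibre. So $\deg p_{x,w}<(L(w)-L(x))/2$. Together with bar invariance, these bounds characterize the Kazhdan--Lusztig element \cite[Theorem 5.2]{Lu}.
\hfill$\square$

\section{The $H^*(X)$-modules $H(\cE_w)$}

\subsection{A Soergel type theorem for $X$}

In this subsection we prove Theorem \ref{second}. Write $C=H^*(X)$.

\begin{lemma}\label{filt}
Let $F$ be taut and let $U$ be an open union of cells. Then $H_c^*(U;F)\to H(F)$ is injective, with image $\sum_{C_u\subset U}\xi_uH(F)$. Moreover
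$$\sum_{u\ge x}\xi_uH(F)\Big/\sum_{u>x}\xi_uH(F)\cong F_x[-L(x)].$$
\end{lemma}

\begin{proof}
We may replace $X$ by a closed finite union of cells containing the support of $F$. Let $C_u$ be a closed cell of $U$. The class $\xi_u$ vanishes on $X\setminus U$, so it lifts to $H^*_c(U)$. Evaluation on $[X_u]$ shows that the lift restricts to the generator of $H_c^{L(u)}(C_u)$. Multiplication by the lift, followed by restriction, gives maps
$$H(F)\to H_c^*(U;F)\to H_c^*(C_u;F)\cong F_u[-L(u)].$$
Their composition is the restriction $H(F)\to F_u$, up to the shift, so it is surjective. Therefore
$$0\to H_c^*(U\setminus C_u;F)\to H_c^*(U;F)\to H_c^*(C_u;F)\to0$$
is exact. The same surjectivity shows that the image of $H_c^*(U;F)$ in $H(F)$ is the sum of $\xi_uH(F)$ and the image of $H_c^*(U\setminus C_u;F)$. One can pass from $X$ to $U$, and from $U$ to the empty set, by removing one closed cell at a time. This proves the first assertion. For the second, take $U=\bigcup_{u\ge x}C_u$ and its closed cell $C_x$.
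\end{proof}

\noindent{\it Proof of Theorem \ref{second}.}
Let $P(F,F')$ be the statement that
$$\Hom^\bullet(F,F')\to\Hom_C(H(F),H(F'))$$
is bijective. For $F\in\cH$ and $F'=\delta$, this map is the transpose of $H(F)/C^{>0}H(F)\to F_e$. That is an isomorphism by Lemma \ref{filt}, so $P(F,\delta)$ holds.

Next we show that $P(\theta_sF,F')$ and $P(F,\theta_sF')$ are equivalent. Put $\pi=\pi_s$ and $C^s=H^*(X^s)$. The classes $1$ and $\xi_s$ give an isomorphism $\pi_*\bF\cong\bF\oplus\bF[-m_s]$. Hence they form a basis of $C$ over $C^s$, and the projection formula gives $H(\theta_sF)=C\otimes_{C^s}H(F)$. Fibre integration $\mathrm{tr}:C\to C^s$ sends $1$ to $0$ and $\xi_s$ to $1$, so the pairing $\mathrm{tr}(ab)$ is perfect over $C^s$. For $N=H(F)$ and $N'=H(F')$ we therefore have bijections
$$\Hom_C(C\otimes_{C^s}N,N')\to\Hom_{C^s}(N,N')\leftarrow\Hom_C(N,C\otimes_{C^s}N').$$
They are given by composing with $n\mapsto1\otimes n$ and with $\mathrm{tr}\otimes\mathrm{id}$. These two maps are induced by the unit $\mathrm{id}\to\pi_*\pi^*$ and the counit $\pi_*\pi^!\to\mathrm{id}$, which define the bijections (\ref{adj}). So hypercohomology intertwines the two pairs of bijections, and the equivalence follows.

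By induction on the length of $\bt$, the statement $P(B(\bs),B(\bt))$ holds for all words. Passing to summands gives (a).

For (b), we have $H(B(\bs))=A(\bs)$ by Proposition \ref{bs}. By (a), indecomposable complexes give indecomposable graded modules. The summands of $B(\bs)$ other than $\cE_w$ are supported on $X_w\setminus C_w$, where $\xi_w$ vanishes, whereas $\xi_w(\bs)=y_1\cdots y_l\neq0$. Part (c) is contained in Lemma \ref{filt}.
\hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{rescale}.}
The space $A(\bs)$ and the operators $\xi_u(\bs)$ are the same for $X$ and $X'$, apart from the grading. If $m'_s=rm_s$, the gradings are proportional, and Theorem \ref{second} gives $p'_{x,w}(q)=p_{x,w}(q^r)$. In general, a finite dimensional indecomposable graded module stays indecomposable when the grading is forgotten \cite{GG}. So $H(\cE_w)$ and $H(\cE'_w)$ are isomorphic as spaces with operators $\xi_u$, and $p'_{x,w}(1)=p_{x,w}(1)$.

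Now let $\mathfrak g_0$ be split, and let $X'$ belong to its complexification, regarded as a real Lie algebra. Then $X'$ is the complex (affine) flag variety. The $\cE_w'$ are its parity sheaves, since these are also the dense summands of Bott--Samelson complexes \cite{JMW}. Complex conjugation on $X'$ acts by conjugation on the coordinate of each simple root subgroup (for loop groups see \cite{Mi} and \cite[Section 3.1]{JM}). Its fixed set is $X$, and $X_s\subset X_s'$ is $\bR P^1\subset\bC P^1$. The vertical bundle of $\pi_t'$ has some degree $d$ on $X'_s$, and the vertical bundle of $\pi_t$ is its real part. So $c_{s,t}$ and $c'_{s,t}$ both equal $d$ mod 2. All other Cartan numbers vanish for degree reasons, and the first part applies with $r=2$.
\hfill$\square$

\subsection{The Cartan numbers}\label{cartan}

For split and complex algebras, the degree $d$ in the last proof is a Cartan integer up to sign. So the Cartan numbers are the entries of the Cartan matrix mod 2. To treat the other algebras we begin with three general rules.

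\begin{lemma}\label{rules}
(a) $c_{t,t}=0$.

(b) If $t$ differs from and commutes with every letter in a reduced word for $u$, then $c_{u,t}=0$.

(c) If $s,t\in S$ and $st$ has order $3$, then $c_{s,t}=1$.
\end{lemma}

\begin{proof}
Part (a) holds because a sphere has even Euler characteristic. For the other parts we evaluate one class on two Bott--Samelson manifolds, using Proposition \ref{bs}.

In (b) we may assume $L(u)=m_t$. Evaluate $\xi_t^2$ on $[X_{ut}]$. A reduced word ending in $t$ gives $c_{u,t}$, and one beginning with $t$ gives $y_1^2=0$.

In (c), evaluate $\xi_t\xi_{ts}$ on $[X_{sts}]$. The word $(t,s,t)$ gives $(y_1+y_3)y_1y_2=y_1y_2y_3$. The word $(s,t,s)$ gives $y_2^2y_3=c_{s,t}\,y_1y_2y_3$.
\end{proof}

For $\mathfrak{so}(n,n+k)$ with $n\ge2$ and $k\ge1$, the Weyl group has type $B_n$. We number $S$ so that $s_1,\dots,s_{n-1}$ are the standard generators of $S_n$. They have multiplicity 1, and $m_{s_n}=k$.

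\begin{lemma}\label{so}
For the flag manifold of $\mathfrak{so}(n,n+k)$, we have $c_{u,s_n}=1$ if and only if $k<n$ and $u=s_{n-k}\cdots s_{n-1}$.
\end{lemma}

\begin{proof}
The space $X$ consists of the complete isotropic flags in $\bR^{n,n+k}$. An isotropic $n$-plane is the graph of an isometric embedding $\varphi:\bR^n\to\bR^{n+k}$. Hence
\begin{equation}\label{prod}
X=\mathrm{Fl}(\bR^n)\times V,
\end{equation}
where $V$ is the Stiefel manifold of such embeddings. Let $\ell\subset\bR^n$ be the line orthogonal to the hyperplane of the flag. The map $\pi_{s_n}$ forgets $\varphi|_\ell$, so its vertical bundle is $\Hom(\ell,\varphi(\bR^n)^\perp)$. The bundle $\varphi(\bR^n)^\perp$ is stably trivial of rank $k$. It follows that $D_{s_n}=w_1(\ell)^k$.

If $L(u)=k$ and $u\ne s_n$, then $u\in S_n$. The map $\ell:X_u\to\bR P^{n-1}$ has a $k$-dimensional image only if $u$ is minimal in $uS_{n-1}$. This means that $k<n$ and $u=s_{n-k}\cdots s_{n-1}$. In that case the map has degree one onto a linear $\bR P^k$.
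\end{proof}

\noindent{\it Proof of Theorem \ref{third} (a).}
In real rank at most one there is nothing to prove beyond Lemma \ref{rules} (a). The remaining simple algebras which are neither split nor complex are listed below, following \cite[Chapter X, Table VI]{He}.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
$\mathfrak g_0$ & $W$ & $(m_s)$\\
\hline
$\mathfrak{sl}(n+1,\mathbb H)$ & $A_n$ & $4,\dots,4$\\
$\mathfrak e_{6(-26)}$ & $A_2$ & $8,8$\\
\hline
$\mathfrak{su}(n,n+k)$, $k\ge0$ & $B_n$ & $2,\dots,2,2k+1$\\
$\mathfrak{sp}(n,n+k)$, $k\ge0$ & $B_n$ & $4,\dots,4,4k+3$\\
$\mathfrak{so}^*(4n)$ & $B_n$ & $4,\dots,4,1$\\
$\mathfrak{so}^*(4n+2)$ & $B_n$ & $4,\dots,4,5$\\
$\mathfrak e_{6(-14)}$ & $B_2$ & $6,9$\\
$\mathfrak e_{7(-25)}$ & $B_3$ & $8,8,1$\\
\hline
$\mathfrak{so}(n,n+k)$, $k\ge2$ & $B_n$ & $1,\dots,1,k$\\
$\mathfrak e_{6(2)}$, $\mathfrak e_{7(-5)}$, $\mathfrak e_{8(-24)}$ & $F_4$ & $1,1,k,k$ with $k=2,4,8$\\
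\hline
\end{tabular}
\end{center}

In every row, the two ends of an edge of order 4 have different multiplicities. So Lemma \ref{rules} gives the required value of $c_{u,t}$ whenever $u\in S$. If $u\notin S$ and $L(u)=m_t$, then all letters of $u$ have multiplicity less than $m_t$. No such $u$ exists in the first block. None exists in the second block either, since there exactly one generator has odd multiplicity and the others have the same even multiplicity. For $\mathfrak{so}(n,n+k)$ we use Lemma \ref{so}.

In type $F_4$ such an element lies in $\langle s_1,s_2\rangle$, so $L(u)\le3$ and only $\mathfrak e_{6(2)}$ remains. There $c_{u,s_4}=0$ by Lemma \ref{rules} (b). The numbers $c_{u,s_3}$ are computed in the flag manifold of the Levi subalgebra belonging to $s_1,s_2,s_3$, which is that of $\mathfrak{so}(3,5)$. Thus $c_{s_1s_2,s_3}=1$ is the only additional nonzero Cartan number.

In an affine flag variety, the extra generator has the multiplicity of the highest restricted root. We take the following algebras.
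\begin{itemize}
\item For $\tilde B_n$, take $\mathfrak{so}(n,n+k)$ with $k>n(n-1)$. The generators of multiplicity 1 generate a group of type $D_n$, on which $L\le n(n-1)$.
\item For $\tilde C_n$, take $\mathfrak{sp}(n,n)$. The multiplicities are $3,4,\dots,4,3$.
\item For $\tilde F_4$, take $\mathfrak e_{8(-24)}$. The multiplicities are $1,1,1,8,8$, and $L\le6$ on the subgroup of type $A_3$.
\end{itemize}
In each case $L(u)=m_t$ forces $u\in S$, and Lemma \ref{rules} applies as before.
\hfill$\square$

\subsection{Comparison with Soergel bimodules}\label{bimod}

Throughout this subsection $X$ is decoupled. Let $R$ be the polynomial ring over $\bF$ on generators $\alpha_s,\omega_s$ of degree $m_s$, for $s\in S$, and let $Q$ be its fraction field. On the span of the generators define linear forms by $\partial_s\alpha_t=c_{s,t}$ and $\partial_s\omega_t=\delta_{st}$. The formula $s(\lambda)=\lambda+\partial_s(\lambda)\alpha_s$ defines a degree preserving action of $W$ on $R$. The ring $R$ is free over $R^s$ with basis $1,\omega_s$.

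For a word $\bs$ put
$$\mathfrak B(\bs)=R\otimes_{R^{s_1}}R\otimes\dots\otimes_{R^{s_l}}R.$$
For $\varepsilon\in\{0,1\}^l$ write $w_j=s_1^{\varepsilon_1}\cdots s_j^{\varepsilon_j}$ and $\mathrm{ev}_\varepsilon(r_0\otimes\dots\otimes r_l)=\prod_jw_j(r_j)$. These maps identify $Q\otimes_R\mathfrak B(\bs)$ with $\bigoplus_\varepsilon Q$. The {\it $w$-part} is the sum of the factors with $w_l=w$. The action of $W$ need not be faithful, and following Abe \cite{Ab1} a morphism is a bimodule map which preserves the $w$-parts. The category $\cS$ consists of the summands of finite sums of shifts of the $\mathfrak B(\bs)$.

\begin{lemma}\label{reduce}
We have $\bF\otimes_R\mathfrak B(\bs)\cong A(\bs)$. The element $\xi_u(\bs)$ has a lift to $\mathfrak B(\bs)$ which acts on the $w$-part by an element of $R$ depending only on $u$ and $w$. This element is zero if $w=e\ne u$.
\end{lemma}

\begin{proof}
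Denote by $\lambda^{(j)}$ the element $\lambda$ placed in the $j$-th factor, $0\le j\le l$, and put $y_j=\omega_{s_j}^{(j-1)}+\omega_{s_j}^{(j)}$. The $y_J$ form a basis of the left $R$-module $\mathfrak B(\bs)$. For linear $\lambda$ we have
$$\lambda^{(j)}=\lambda^{(j-1)}+\partial_{s_j}(\lambda)y_j,\qquad\mathrm{ev}_\varepsilon(y_j)=\varepsilon_j\,w_{j-1}(\alpha_{s_j}).$$
It follows that
$$y_j^2=y_j\alpha_{s_j}^{(j-1)}=y_j\Big(\alpha_{s_j}^{(0)}+\sum_{i<j}c_{s_i,s_j}y_i\Big).$$
After applying $\bF\otimes_R-$, this is the relation in (\ref{alg}).

We lift $\xi_u(\bs)$ by formula (\ref{xi}), and argue as in Billey \cite{Bi}. Let $x_u$, $u\in W$, be the standard basis of the nil-Coxeter algebra over $R$. Then $\mathrm{ev}_\varepsilon\xi_u(\bs)$ is the coefficient of $x_u$ in the ordered product
$$\prod_{j:\ \varepsilon_j=1}\big(1+w_{j-1}(\alpha_{s_j})x_{s_j}\big).$$
We must show that this product depends only on $w_l$. It is enough to check the Coxeter relations. Write $\alpha,\beta,a,b$ for $\alpha_s,\alpha_t,x_s,x_t$. The word $(s,s)$ gives $(1+\alpha a)^2=1$. If $st$ has order 2, the two factors commute. For orders 3 and 4, the alternating word beginning with $s$ gives respectively
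\begin{align*}
&(1+\alpha a)(1+(\alpha+\beta)b)(1+\beta a)\\
&\qquad=1+(\alpha+\beta)(a+b+\alpha\,ab+\beta\,ba+\alpha\beta\,aba),\\
&\big((1+\alpha a)(1+\beta b)\big)^2\\
&\qquad=1+\alpha\beta(ab+ba+\alpha\,aba+\beta\,bab+\alpha\beta\,abab).
\end{align*}
Both expressions are symmetric in $s$ and $t$. For $w_l=e$ the product equals the empty product, which gives the last assertion.
\end{proof}

\noindent{\it Proof of Theorem \ref{third} (b).}
By Lemma \ref{reduce}, morphisms commute with the lifts of the $\xi_u$. So we have maps
$$\Psi:\bF\otimes_R\Hom^\bullet(\mathfrak B(\bs),\mathfrak B(\bt))\to\Hom_C(A(\bs),A(\bt)),$$
compatible with composition and degrees. By Theorem \ref{second} the target is $\Hom^\bullet(B(\bs),B(\bt))$. Its dimension is $n_e(\br)$, with $\br$ as in the proof of Lemma \ref{extend}. We show that $\Psi$ is bijective.

The functor $-\otimes_{R^s}R$ is self-adjoint up to shift, both on $\cS$ and on right $R$-modules, with the same unit and counit \cite{Ab1}. These adjunctions commute with $\bF\otimes_R-$. It is therefore enough to treat the pair $(\br,\emptyset)$, and to show that for this pair $\Psi$ is injective with source of dimension $n_e(\br)$.

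Let $\mathfrak B^e$ be the image of $\mathfrak B(\br)$ in its $e$-part. It is a graded $R$-module of rank $n_e(\br)$, and $\Hom^\bullet(\mathfrak B(\br),R)=\Hom_R(\mathfrak B^e,R)$. By Lemma \ref{reduce}, $\bF\otimes_R\mathfrak B^e$ is a quotient of $A(\br)/C^{>0}A(\br)$. The latter space has dimension $n_e(\br)$ by Lemma \ref{filt}. So $\mathfrak B^e$ is generated by $n_e(\br)$ elements, and hence is free. The surjection $\mathfrak B(\br)\to\mathfrak B^e$ then splits over $R$, which gives both assertions.

Finally, the kernel of $\bF\otimes_R-$ on degree zero endomorphisms is nilpotent, as in Lemma \ref{equiv}. So idempotents lift, and the equivalence extends to summands.
\hfill$\square$

\section{Examples and counterexamples}\label{examples}

\subsection{Examples}

We show that the basis $b_w$ for $\mathfrak{so}(n,n+k)$ depends on $k$. Use the notation of Lemma \ref{so}, let $p:X\to V$ be the projection in (\ref{prod}), and put $\varphi_0=p(o)$. Let $v$ be the longest element of $S_n$, and let $w=s_1s_2\cdots s_nv$. We claim that for $x\le w$,
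\begin{equation}\label{stunted}
p_{x,w}=\begin{cases}1+q+\dots+q^{\min(k,n)-1}&\text{if }x\in S_n,\\ 1&\text{otherwise.}\end{cases}
\end{equation}

Consider the sphere bundle
$$\tilde Y=\{(\ell,\varphi)\in\bR P^{n-1}\times V\ :\ \varphi=\varphi_0\text{ on }\ell^\perp\}$$
over $\bR P^{n-1}$, and the projection $g:\tilde Y\to V$. The natural map $Z(s_1,\dots,s_n)\to\tilde Y$ is a map of degree one between closed manifolds. So $g_*\bF$ is a summand of $p_*B(s_1,\dots,s_n)$. The functor $p^*p_*$ is convolution with the constant sheaf on the manifold $X_v=\mathrm{Fl}(\bR^n)$, which lies in $\cH_M$ for the same reason. Hence $p^*g_*\bF$ belongs to $\cH$. Its support is $X_w$.

The map $g$ collapses the section $\varphi=\varphi_0$ to a point and is injective elsewhere. The normal bundle of the section is $\Hom(\ell,\bR^k)$. So the map from the costalk to the stalk of $g_*\bF$ at $\varphi_0$ is multiplication by $w_1(\ell)^k$ on $H^*(\bR P^{n-1})$. The image of this map is the stalk of a maximal skyscraper summand (cf. \cite[Section 3]{JMW}). The complementary summand $E$ is indecomposable, because the complement of the section is connected, and its stalk at $\varphi_0$ is the cokernel of the map. By the K\"unneth formula, $\End(p^*E)$ is the sum of $\End(E)$ and a nilpotent ideal. Thus $p^*E$ is indecomposable, so $p^*E=\cE_w$. This proves (\ref{stunted}).

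For $x\in S_n$ we have $L(w)-L(x)\ge n+k-1>2(\min(k,n)-1)$. So $b_w$ is the Kazhdan--Lusztig element for every $k$. Also $p_{e,w}(1)=\min(k,n)$, which distinguishes the cases $k=1,\dots,n$. By Corollary \ref{rescale}, every decoupled flag manifold of type $B_n$ has $p_{e,w}(1)=n$.

\subsection{Counterexamples}

The equality with the Kazhdan--Lusztig element can fail. Take $\mathfrak{so}(2,2+k)$ with $k\ge2$, and write $s=s_1$ and $t=s_2$. Then
$$\ch B(t,s,t)=T_{tst}+T_{ts}+T_{st}+T_s+(1+q^k)(T_t+1).$$
Since $p_{x,tst}(0)=1$, a nonzero complement of $\cE_{tst}$ in $B(t,s,t)$ would have to be $\cE_t[-k]$ or $\delta[-k]$. The complement must be invariant under $F\mapsto(\bD F)[-2k-1]$. This operation sends the two candidates to $\cE_t[-1]$ and $\delta[-k-1]$, so neither occurs. Hence $p_{t,tst}=1+q^k$.

The Kazhdan--Lusztig element is obtained, up to normalization, by subtracting $(q+q^k)(T_t+1)$ from $\ch B(t,s,t)$. Its polynomial at $t$ is $1-q$. By Corollary \ref{basis}, this Schubert variety has no small resolution over $\bR$.

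The choice of characteristic 2 is also essential. Let $X=\mathrm{Fl}(\bR^3)$, with $S=\{s,t\}$, and form the complexes $B(\bs)$ over a field $\Bbbk$ of characteristic different from 2. The map $Z(s,t,s)\to X$ is the real blow-up of the orientable $3$-manifold $X$ along the circle $X_s$. So $Z(s,t,s)$ is not orientable, and $H^3(Z(s,t,s);\Bbbk)=0$. It follows that the constant sheaf on $X$ is not a summand of $B(s,t,s)$.

The only cohomology sheaves of $B(s,t,s)$ are this constant sheaf and, in degree one, a local system of rank one on $X_s$. The complex is therefore indecomposable. The same holds for $B(t,s,t)$, with $X_t$ in place of $X_s$. Thus two reduced words for the same element give different indecomposable complexes with full support, and Proposition \ref{class} is false over $\Bbbk$.

\end{document}
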